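\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\Tm}{T_{\rm mix}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\var}{Var}

\title[Cutoff for diffusive shuffles]{Cutoff phenomenon for the overhand, Rudvalis and torus shuffles and for the fifteen puzzle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a criterion under which $n$ labeled cards, rearranged by independent random moves, reach equilibrium in $\frac12\log n$ times the relaxation time of one card. The moves need not be transpositions, and neither reversibility nor monotonicity is used. We deduce total variation cutoff, at an explicit time, for four classical chains: the overhand shuffle, the Rudvalis shuffle, the torus shuffle and the fifteen puzzle. For instance, the puzzle on the $N\times N$ torus mixes after $\frac{\pi-1}{\pi^2}N^4\log N$ moves. The proof combines an entropy inequality for two nearly independent partitions with the logarithmic Sobolev inequality for exclusion on the complete graph.
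\end{abstract}

\maketitle

\section{Introduction}

Put $n$ labeled cards on a set $\Lambda$ of $n$ positions, and rearrange them repeatedly by independent random moves. Each card then performs a random walk, which is usually easy to analyze. But the cards exclude each other, and one move may displace many of them. We ask when the motion of one card nevertheless determines the mixing time of the whole deck, including its leading constant.

Our main examples are the following chains, which go back to the 1980s \cite{D,Pem}.
\begin{itemize}
\item \emph{The overhand shuffle.} Fix $p\in(0,1)$. At each step, each of the $n-1$ gaps of the deck is cut independently with probability $p$, and the order of the resulting packets is reversed.
\item \emph{The Rudvalis shuffle.} At each step the top card is moved to the bottom or to the second position from the bottom, with equal probabilities.
\item \emph{The torus shuffle.} The $n=N^2$ cards occupy $\Z_N^2$. At rate one, a uniformly chosen row or column is rotated by one unit in a uniformly chosen direction.
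\item \emph{The fifteen puzzle.} The torus $\Z_N^2$ carries $n=N^2-1$ tiles and one hole. At rate one, the hole is exchanged with a uniformly chosen neighbor. This is an exclusion process with labeled particles that cannot pass each other.
\end{itemize}
Let $\nu_t$ be the law of the chain at time $t$, and let $\mu$ be the uniform measure on the configurations that it can reach. The mixing time is
\[
\Tm(\gep):=\inf\{t:\ \|\nu_t-\mu\|_{\rm TV}\le\gep\}.
\]
By symmetry it does not depend on the starting configuration.

\begin{theorem}\label{main}
For every $\gep\in(0,1)$, as the number of cards tends to infinity,
\[
\Tm(\gep)\sim
\begin{cases}
\dfrac{p^2}{2\pi^2(1-p)}\,n^2\log n&\text{for the overhand shuffle},\\[3mm]
\dfrac{1}{8\pi^2}\,n^3\log n&\text{for the Rudvalis shuffle},\\[3mm]
\dfrac1{\pi^2}\,N^3\log N&\text{for the torus shuffle},\\[3mm]
\dfrac{\pi-1}{\pi^2}\,N^4\log N&\text{for the fifteen puzzle}.
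\end{cases}
\]
\end{theorem}

The right-hand sides do not depend on $\gep$, so the four chains have \emph{cutoff}. To our knowledge this was open for each of them, and only the order of $\Tm$ was known. For the overhand shuffle the order was found by Pemantle \cite{Pem} and Jonasson \cite{J}. For the Rudvalis shuffle it is due to Hildebrand \cite{Hi} and Wilson \cite{W03}, whose lower bound turns out to be sharp. For the torus shuffle, Blumberg, Morris and Senda \cite{BMS} proved the bound $O(N^3\log^3N)$, and Shang \cite{Sh} recently obtained the right order together with a logarithmic Sobolev inequality. For the puzzle, the order is due to Morris and Raymer \cite{MR} and to Chu and Hough \cite{CH}, who also found the scaling limit of one tile, with its factor $\pi-1$.

More is known when the moves are transpositions along the edges of a graph. On the complete graph, cutoff was proved by Diaconis and Shahshahani \cite{DS} for the full deck. Lacoin and Leblond \cite{LL} proved it for any diverging number of unlabeled particles and for $1\ll k\ll\sqrt n$ labeled ones, and noted that no other graph had been treated. Lacoin later settled the segment, and the unlabeled process on the circle \cite{La1,La2}. Very recently, Defant \cite{De} treated the full deck on the circle and Tang and Yang \cite{TY} inhomogeneous segments. Chen \cite{Ch} and Hermon, Kozma and Salez \cite{HKS} treated unlabeled particles on tori. These proofs use special features of transpositions, such as monotonicity, negative dependence or the octopus inequality.

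\medskip

We obtain Theorem \ref{main} from a criterion that uses none of these. Let $Z$ be an abelian group with $|Z|\le n^2$. It is trivial in all our examples except the puzzle, where it records the position of the hole. We write $S_Q$ and $A_Q$ for the symmetric and alternating groups of $Q\subset\Lambda$, seen as subgroups of $S_\Lambda\times Z$. Let $X_t=(\sigma_t,z_t)$ be a random walk on $S_\Lambda\times Z$, in discrete or continuous time. It starts from the identity, its increments multiply on the left, and we assume that they generate a group $\Gamma\supset A_\Lambda$. The card started at $x$ is at $\sigma_t(x)$. With $D(\cdot|\cdot)$ the relative entropy and $\mu$ the uniform measure on $\Gamma$, set
\[
H(\nu):=D(\nu|\mu),\qquad H(t):=H(\nu_t).
\]

A \emph{hierarchy} is a sequence of partitions $\cP_0=\{\Lambda\},\cP_1,\dots,\cP_M$ of $\Lambda$ with two properties. Each block of $\cP_m$ is the union of two blocks of $\cP_{m+1}$, each containing at least a third of it. The blocks of $\cP_M$ have at least three elements, and their size is bounded uniformly in $n$. For $h\in\ell^2(\Gamma)$ and $g\in\Gamma$, put $(gh)(x)=h(g^{-1}x)$ and $\nabla_gh=gh-h$. With $\Av$ denoting a uniform average, define
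\[
\cD_Q(h):=|Q|\Av_{c\text{ $3$-cycle of }Q}\|\nabla_ch\|^2,\qquad \cD_m(h):=\sum_{Q\in\cP_m}\cD_Q(h).
\]
Finally, we measure how evenly a permutation $g$ spreads the blocks by
\[
\rho_m(g):=1\wedge\max_{Q\in\cP_m}\sum_{Q'\in\cP_m}\frac{|Q'|}{n}\left(\frac{n\,|gQ\cap Q'|}{|Q||Q'|}-1\right)^2 .
\]

\begin{theorem}\label{crit}
Consider a sequence of such walks and hierarchies with $n\to\infty$, and times $\theta=\theta_n$, which are integers in discrete time. Suppose that there are constants $C,\alpha>0$ such that:
\begin{itemize}
\item[(A)] for all $t\ge0$ and $0\le m\le M$,
\[
\Av_{s\in(t+\theta,t+2\theta]}\cD_m(\sqrt{\nu_s})\le C2^{-\alpha m}\big(H(t)-H(t+2\theta)\big)+C/n;
\]
\item[(B)] for all fixed integers $m,T\ge1$, $\limsup_{n}\bbE[\rho_m(\sigma_{T\theta})]\le Ce^{-2T}$;
\item[(C)] the image of $X_\theta$ in $\Gamma/A_\Lambda$ has relative entropy $o(1)$.
\end{itemize}
Then for every $\gep\in(0,1)$, all large $n$ and all $t\geq0$,
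\begin{equation}\label{decay}
H(t)\le C_\gep\big(1+ne^{-(2-\gep)t/\theta}\big)\log n ,
\end{equation}
and $\Tm(\gep)\le(\frac12+o(1))\,\theta\log n$.
\end{theorem}

The conclusion has a sharp constant, although (A) is only required up to a constant and can be checked by comparison arguments. The only sharp input is (B), a law of large numbers on the time scale $\theta$. The matching lower bounds come from Wilson's method \cite{W04}. We do not determine the width of the cutoff window.

The criterion also applies to arbitrary bounded moves in a box, with no translation invariance. Call a $3$-cycle \emph{local} if its support is a connected subset of the lattice.

\begin{theorem}\label{local}
Fix $d,r\ge1$ and let $\Lambda=\{0,\dots,N-1\}^d$. Apply each $g\in S_\Lambda$ at a rate $w(g)=w(g^{-1})\in\{0\}\cup[1/r,r]$, which vanishes unless the support of $g$ has diameter at most $r$. Assume that every local $3$-cycle is a product of at most $r$ moves of positive rate, supported within distance $r$ of it. If $\lambda$ is the spectral gap of the motion of one card, then $\Tm(\gep)\sim\log n/(2\lambda)$ for every $\gep\in(0,1)$.
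\end{theorem}

The remaining sections are arranged in this way.
\begin{itemize}
\item Section \ref{sred} reduces the problem to a coarse-grained deck and proves Theorem \ref{crit}.
\item Section \ref{sbox} gives tools for lattices and proves Theorem \ref{local}.
\item Sections \ref{sdeck}, \ref{storus} and \ref{spuzzle} prove Theorem \ref{main} for the two linear decks, the torus shuffle and the puzzle respectively.
\end{itemize}

\section{Reduction to a coarse-grained deck}\label{sred}

The constant $C$ does not depend on $n$ and may change from line to line. We use the chain rule, convexity and data processing for $D$, Pinsker's inequality, and the entropy inequality $p(F)\le D(p|q)+\log q(e^F)$. We also use that $\|\sqrt p-\sqrt q\|^2$ is jointly convex and at most $D(p|q)$, and that $\|\nabla_{gg'}h\|\le\|\nabla_gh\|+\|\nabla_{g'}h\|$. The function $H(t)$ is non-increasing. In continuous time, with jump rates $w$, one has for $t>0$
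\begin{equation}\label{prod}
-H'(t)=\sum_gw(g)D(g\nu_t|\nu_t)\ge\sum_gw(g)\|\nabla_g\sqrt{\nu_t}\|^2 .
\end{equation}

The \emph{coarse-grained deck} of level $m$ is $Y=(Y_x)_{x\in\Lambda}$, where $Y_x$ is the block of $\cP_m$ containing $\sigma(x)$. Let $H_m(\nu)$ be the relative entropy of the law of $Y$ under $\nu$ with respect to its law under $\mu$. We first show that a well spread permutation leaves little coarse entropy, provided that $H-H_m$ was small. We then show that (A) keeps $H-H_m$ small.

\subsection{Two nearly independent partitions}

\begin{proposition}\label{two}
Let $K=2^m$ and $n>K^2$. For every $g\in\Gamma$ and every probability measure $\nu$ on $\Gamma$,
\[
H_m(g\nu)\le2\big(H(\nu)-H_m(\nu)\big)+2\rho_m(g)H(\nu)+2K^2\log(n+1).
\]
\end{proposition}

\begin{proof}
As $H_m(g\nu)\le H(\nu)$, we may assume $\rho:=\rho_m(g)<1$. Let $p(Q,Q')=|gQ\cap Q'|/n$. This is a probability measure on $\cP_m^2$. Call its marginals $p_1,p_2$, and set $P(Q,Q')=p(Q,Q')/p_1(Q)$. We claim that every probability measure $q$ on $\cP_m^2$, with marginals $q_1,q_2$, satisfies
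\begin{equation}\label{single}
D(q_2|p_2)+(2-2\rho)D(q_1|p_1)\le2D(q|p).
\end{equation}
We may assume $q\ll p$. Set $r=q_1P$. By data processing, $D(q_2|r)\le D(q|p)-D(q_1|p_1)$. Next,
\[
\frac r{p_2}-1=\sum_Q(q_1-p_1)(Q)\Big(\frac{P(Q,\cdot)}{p_2}-1\Big).
\]
The triangle inequality and Pinsker's inequality give $\|r/p_2-1\|^2_{L^2(p_2)}\le2\rho D(q_1|p_1)$. By the entropy inequality,
\begin{align*}
D(q_2|p_2)&=D(q_2|r)+q_2\big(\log(r/p_2)\big)\le2D(q_2|r)+\log r(r/p_2)\\
&\le2D(q_2|r)+\|r/p_2-1\|^2_{L^2(p_2)} .
\end{align*}
This proves \eqref{single}.

Like other entropic forms of hypercontractivity (see \cite{AG,CC}), inequality \eqref{single} tensorizes: it holds for measures $q$ on $(\cP_m^2)^n$, with $p,p_1,p_2$ replaced by their $n$-th powers. To see this, apply \eqref{single} to the law of the $i$-th pair given the previous pairs, average, and sum over $i$. The right-hand sides add up to $2D(q|p^{\otimes n})$. On the left, convexity lets us condition only on the previous first coordinates, or only on the previous second coordinates.

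Now let $Y'_x$ be the block containing $g\sigma(x)$. For every $\sigma$, the sequence $(Y_x,Y'_x)_{x\in\Lambda}$ has empirical distribution exactly $p$. Under $\mu$ it is uniform on the set of sequences with this property. This is true even if $\sigma$ is restricted to be even, because two of the $n>K^2$ pairs coincide. The measure $p^{\otimes n}$ is constant on this set and gives it mass at least $(n+1)^{-K^2}$ \cite[Section 11.1]{CT}. So, if $q$ is the law of $(Y,Y')$ under $\nu$,
\[
D(q|p^{\otimes n})\le H(\nu)+K^2\log(n+1).
\]
In the same way $D(q_1|p_1^{\otimes n})\ge H_m(\nu)$ and $D(q_2|p_2^{\otimes n})\ge H_m(g\nu)$. Insert these three bounds in the tensorized inequality, and use $H_m\le H$.
\end{proof}

\subsection{The entropy inside the blocks}

We use the theorem of Lee and Yau \cite{LY} for exclusion on the complete graph. Let $u$ be the uniform measure on the $k$-element subsets of an $L$-element set, with $L/3\le k\le2L/3$. Then, for a universal $C$ and every probability measure $q$,
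\begin{equation}\label{BL}
D(q|u)\le CL\sum_S\Av_{a\in S,\,b\notin S}\Big(\sqrt{q(S\cup\{b\}\setminus\{a\})}-\sqrt{q(S)}\Big)^2 .
\end{equation}
For a subgroup $G$ of $\Gamma$, write $G\nu=\Av_{g\in G}g\nu$. Then $H(\nu)-H(G\nu)$ is the mean relative entropy of $\nu$ conditioned on a $G$-orbit. Set $G_m=\prod_{Q\in\cP_m}A_Q$.

\begin{lemma}\label{multi}
For every $\nu$ and $m$, one has $H(\nu)-H(G_m\nu)\le C\sum_{j=m}^M\cD_j(\sqrt\nu)$.
\end{lemma}

\begin{proof}
Let $G_{M+1}$ be trivial. We telescope over $j$ and use the subadditivity of entropy on the product group $G_j$. It is then enough to show, for $Q\in\cP_j$ and $\nu'=G_{j+1}\nu$, that
\[
H(\nu')-H(A_Q\nu')\le C\cD_Q(\sqrt\nu).
\]
The map $\nu\mapsto\cD_Q(\sqrt\nu)$ is convex, and invariant under each $g$ with $gQ=Q$. Hence averaging over such $g$ can only decrease it, and we may replace $\nu$ by $\nu'$ on the right. For $j=M$, the bound is then the logarithmic Sobolev inequality on a group of bounded size generated by its $3$-cycles.

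For $j<M$, let $Q',Q''$ be the two halves of $Q$ and let $E=(S_{Q'}\times S_{Q''})\cap A_Q$. Choose $x\ne x'$ in $Q'$ and $y\ne y'$ in $Q''$ uniformly. The law of a $3$-cycle built on three of these points is at most $C$ times the uniform law on the $3$-cycles of $Q$.

The measure $\nu'$ is invariant under $A_{Q'}\times A_{Q''}$, which has index two in $E$. The other coset contains
\[
(x\,x')(y\,y')=[(x\,x')(x\,y)]\,[(x\,y)(y\,y')],
\]
a product of two such $3$-cycles. The two-point logarithmic Sobolev inequality therefore gives $H(\nu')-H(E\nu')\le C\cD_Q(\sqrt{\nu'})$.

On each $A_Q$-orbit, $E\nu'$ depends only on the set of cards lying in $Q'$. The $3$-cycle $x\to y\to x'\to x$ exchanges a uniform card of this set with a uniform card of $Q''$. So \eqref{BL} gives
\[
H(E\nu')-H(A_Q\nu')\le C\cD_Q(\sqrt{E\nu'})\le C\cD_Q(\sqrt{\nu'}).\qedhere
\]
\end{proof}

\subsection{Upper bound on $\Tm$}

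We now prove Theorem \ref{crit}. Write $I_t=(t+\theta,t+2\theta]$. As $M=O(\log n)$, Lemma \ref{multi} and (A) give, uniformly in $t$ and $m$,
\begin{equation}\label{micro}
\Av_{s\in I_t}\big[H(s)-H(G_m\nu_s)\big]\le C_12^{-\alpha m}\big(H(t)-H(t+2\theta)\big)+o(1).
\end{equation}
The elements of $\Gamma$ that preserve every block of $\cP_m$ form a group in which $G_m$ has index at most $2^K|Z|$. Therefore $H(G_m\nu)\le H_m(\nu)+\log(2^K|Z|)$. It follows that $F(s):=H(s)-H_m(\nu_s)$ satisfies
\[
\Av_{s\in I_t}F(s)\le C_12^{-\alpha m}H(t)+C_m\log n .
\]

Fix an integer $T$, and then $m$ with $2^{-\alpha m}\le e^{-2T}$. We have $\nu_{s+T\theta}=\bbE[X_{T\theta}\,\nu_s]$, and $H_m$ is convex. Proposition \ref{two} thus yields, for $s\in I_t$,
\begin{align*}
H(t+(T+2)\theta)&\le F(s+T\theta)+H_m(\nu_{s+T\theta})\\
&\le F(s+T\theta)+2F(s)+2\bbE[\rho_m(\sigma_{T\theta})]H(t)+C_m\log n .
\end{align*}
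Average over $s$ and use (B). For $n$ large and all $t$, we obtain
\[
H(t+(T+2)\theta)\le C_2e^{-2T}H(t)+C_m\log n,
\]
where $C_2$ depends neither on $T$ nor on $m$. Choose $T$ so that $C_2e^{-2T}\le e^{-(2-\gep)(T+2)}$. Iterating from $H(0)\le Cn\log n$ gives \eqref{decay}.

In particular $H(t)=O(\log n)$ for $t\ge\theta\log n/(2-\gep)$. To finish, take $m=0$ in \eqref{micro}. The quantity $H(G_0\nu_s)$ is the relative entropy of the walk induced on $\Gamma/A_\Lambda$. By (C) and monotonicity, it is $o(1)$ for all $s\ge\theta$. Hence
\[
H(t+2\theta)\le\frac{C_1}{1+C_1}H(t)+o(1).
\]
After a further time $O(\theta\log\log n)$ the entropy is $o(1)$. We conclude by Pinsker's inequality, since $\gep$ is arbitrary. \qed

\section{Bounds for shuffles of a box}\label{sbox}

From now on $\Lambda$ is a box of side $N$ in $\Z^d$. For the puzzle, one corner is removed. We build a hierarchy by halving all boxes along each coordinate in turn, and we stop as soon as some side is shorter than $8$. All sides of the boxes of $\cP_m$ are then of order $\ell_m:=N2^{-m/d}$.

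\subsection{Three lemmas}

The first lemma is a path comparison in the manner of Diaconis and Saloff-Coste \cite{DSC}.

\begin{lemma}\label{paths}
For $Q\in\cP_m$ and $h\in\ell^2(\Gamma)$,
\[
\cD_Q(h)\le C\ell_m^2\sum_{c\text{ local in }Q}\|\nabla_ch\|^2.
\]
Consequently {\rm(A)} holds, with $\alpha=2/d$, as soon as
\begin{equation}\label{Aloc}
\Av_{s\in I_t}\sum_{c\text{ local}}\|\nabla_c\sqrt{\nu_s}\|^2\le\frac C{N^2}\Big(H(t)-H(t+2\theta)+\frac1n\Big)\quad\text{for all }t\geq 0.
\end{equation}
\end{lemma}

\begin{proof}
A uniform $3$-cycle of $Q$ is $(y\,x)(y\,x')$, with $x,x',y$ uniform and distinct. Join $y$ to $x$ by adjusting one coordinate at a time, going around the missing corner if necessary. Let $s_1,\dots,s_k$ be the transpositions along the successive edges. Then $(y\,x)=s_1\cdots s_k\cdots s_1$. Do the same for $(y\,x')$.

The concatenated word has even length $O(\ell_m)$, and consecutive letters share a vertex. Grouping the letters in pairs, we obtain local $3$-cycles or the identity. Each edge is used at most four times, and it is used with probability $O(\ell_m/|Q|)$. The Cauchy--Schwarz inequality gives the result.
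\end{proof}

Let $e_q(y)=e^{2\pi iq\cdot y}$, $q\in\Z^d$, be the Fourier modes of the unit torus. For the overhand shuffle we use instead the modes $e_q(y)=\cos(\pi qy)$, $q\ge0$, of the unit interval.

\begin{lemma}\label{fourier}
Suppose that for every $T\geq1$ there is a random shift $v$ of the torus, with $v=0$ in the case of the interval, such that
\[
\frac1n\sum_{x\in\Lambda}\psi(x)\Big[e_q\Big(\frac{\sigma_{T\theta}(x)}N+v\Big)-e^{-|q|^2T}e_q\Big(\frac xN\Big)\Big]\longrightarrow0
\]
in probability, for every fixed $q\ne0$ and every sequence of functions $\psi:\Lambda\to[-1,1]$. Then {\rm(B)} holds.
\end{lemma}

\begin{proof}
The empirical measure of the pairs $(x/N,\sigma_{T\theta}(x)/N+v)$ converges weakly, in probability, to $p_T(x,y)\,dx\,dy$. Here $p_T$ is the heat kernel with eigenvalues $e^{-|q|^2T}$, so $|p_T-1|\le Ce^{-T}$. As the limit has a bounded density, the convergence is uniform over products of two boxes, and the shift does no harm. For fixed $m$, the ratios $|Q|/n$ are bounded below. Thus $|n|\sigma_{T\theta}Q\cap Q'|/(|Q||Q'|)-1|\le Ce^{-T}+o(1)$ in probability.
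\end{proof}

The last lemma is Wilson's method \cite{W04}, with complex eigenvalues as in \cite{W03} and approximate eigenfunctions as in \cite{J}.

\begin{lemma}\label{wilson}
Let $\theta\ge1$, $W:\Gamma\to\mathbb C$ and $\lambda\in\mathbb C$, with $\theta\,{\rm Re}\,\lambda$ bounded below by a positive constant. Write $W_t=W(X_t)$. In discrete time, assume that
\[
\big|\bbE[W_{t+1}|X_t]-e^{-\lambda}W_t\big|\le\delta/\theta,\qquad\var(W_{t+1}|X_t)\le\delta^2/\theta .
\]
In continuous time, with generator $\cL$, assume that
\[
|\cL W+\lambda W|\le\delta/\theta,\qquad\sum_gw(g)|W(g\,\cdot)-W|^2\le\delta^2/\theta .
\]
Then $\bbE|W_t-e^{-\lambda t}W_0|^2\le C\delta^2$ for all $t$. Suppose in addition that the walk is ergodic, that $\theta\,{\rm Re}\,\lambda\to1$, that $|W_0|$ is bounded below and that $\delta\le n^{-1/2+o(1)}$. Then $\Tm(\gep)\ge(\frac12-o(1))\theta\log n$ for every $\gep\in(0,1)$.
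\end{lemma}

\begin{proof}
By Duhamel's formula, $W_t-e^{-\lambda t}W_0$ is the sum of the drift errors and of the martingale increments, those of time $s$ being damped by a factor at most $Ce^{-(t-s)/(C\theta)}$. The first sum is $O(\delta)$. The second has variance $O(\delta^2)$, by orthogonality.

Letting $t\to\infty$ gives $\mu(|W|^2)\le C\delta^2$. Fix $\eta>0$ and take $t=\lfloor(\frac12-\eta)\theta\log n\rfloor$. By Chebyshev's inequality, the event $\{|W|\ge n^{-1/2+\eta/2}\}$ has probability $1-o(1)$ under $\nu_t$ and $o(1)$ under $\mu$.
\end{proof}

When Lemma \ref{wilson} is used for a lower bound with a Fourier mode, we always take $|q|=1$ and let $\psi(x)$ be the sign of ${\rm Re}\,e_q(x/N)$. This keeps $|W_0|$ bounded below.

\subsection{Proof of Theorem \ref{local}}

Let $P_t$ and $\cE$ be the semigroup and the Dirichlet form of one card, relative to the uniform probability on $\Lambda$. The assumptions make $\cE$ comparable to the Dirichlet form of the simple random walk on the box. So $\theta:=1/\lambda$ is of order $N^2$, and the Nash inequality on the box \cite{Nash} gives $nP_\theta(x,x)\le C$. By the spectral decomposition,
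\begin{equation}\label{hk}
|nP_{T\theta}(x,y)-1|\le Ce^{-T}\qquad(T\ge1).
\end{equation}

Writing local $3$-cycles as short words and using \eqref{prod}, we get \eqref{Aloc}. Condition (C) holds because the sign is either constant or flips at rate at least $1/r$.

For $u:\Lambda\to\mathbb R$ and $|\psi|\le1$, let $W^u(\sigma)=\frac1n\sum_x\psi(x)u(\sigma(x))$. Since each move displaces boundedly many cards,
\begin{equation}\label{qv}
\sum_gw(g)|W^u(g\sigma)-W^u(\sigma)|^2\le C\cE(u)/n .
\end{equation}
Apply this to the martingale $s\mapsto W^{P_{t-s}u}(\sigma_s)$. We obtain
\[
\var W^u(\sigma_t)\le\frac Cn\int_0^\infty\cE(P_su)\,ds\le\frac Cn\|u\|_\infty^2.
\]
With $\psi=\ind_Q$ and $u=\ind_{Q'}$, this and \eqref{hk} give (B). Theorem \ref{crit} now yields the upper bound.

For the lower bound, let $u$ be an eigenfunction for $\lambda$ with mean square one. Then $u(x)^2\le e\,nP_\theta(x,x)\le C$. So the choice $\psi={\rm sign}(u)$ makes $W^u({\rm id})$ bounded below. By \eqref{qv}, Lemma \ref{wilson} applies with $\delta=Cn^{-1/2}$. \qed

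\section{The overhand and Rudvalis shuffles}\label{sdeck}

Here $\Lambda=\{1,\dots,n\}$, numbered from the top, $N=n$ and $\Gamma=S_\Lambda$. Write $s_i=(i\ \ i+1)$ for $1\le i<n$, and $s_0=(n\ 1)$.

An overhand shuffle reverses each packet in place and then turns the whole deck over. Conjugation by the second operation preserves the law of the first. We may therefore omit the second operation without changing the distance to equilibrium. For the overhand and Rudvalis shuffles respectively, we set
\[
\theta=\Big\lfloor\frac{p^2n^2}{\pi^2(1-p)}\Big\rfloor\qquad\text{and}\qquad\theta=\Big\lfloor\frac{n^3}{4\pi^2}\Big\rfloor .
\]

\subsection{Entropy production}

\begin{lemma}\label{bits}
Let $g=g(\xi)\in S_\Lambda$ be a function of independent bits $\xi_j$, each taking both values with probability at least $p_0>0$. Suppose that for every $1\le i<n$ there are a set of indices $J_i\subset\{i-1,i,i+1\}$ and two patterns $a,b\in\{0,1\}^{J_i}$ with the following property: changing $\xi_{J_i}$ from $a$ to $b$ turns $g$ into $s_ig$, whatever the other bits. Then, for every $\nu$, the measure $\nu'=\bbE[g\nu]$ satisfies
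\[
\sum_{i=1}^{n-1}\|\nabla_{s_i}\sqrt{\nu'}\|^2\le C(p_0)\big(H(\nu)-H(\nu')\big).
\]
\end{lemma}

\begin{proof}
Let $X'=gX$, where $X$ has law $\nu$ and is independent of $\xi$. Since $H(g\nu)=H(\nu)$, the difference $H(\nu)-H(\nu')$ is the mutual information $I(\xi;X')$. Mutual information is superadditive over independent sets of bits. Splitting the indices modulo $3$, we get
\[
\sum_iI(\xi_{J_i};X')\le3I(\xi;X').
\]
Let $\nu'_a$ and $\nu'_b$ be the laws of $X'$ given $\xi_{J_i}=a$ and $\xi_{J_i}=b$. Then $\nu'_b=s_i\nu'_a$, so
\[
\|\nabla_{s_i}\sqrt{\nu'}\|^2\le2\|\sqrt{\nu'_a}-\sqrt{\nu'}\|^2+2\|\sqrt{\nu'_b}-\sqrt{\nu'}\|^2\le2p_0^{-3}I(\xi_{J_i};X').\qedhere
\]
\end{proof}

For one overhand step, $\xi_i$ tells whether the gap between $i$ and $i+1$ is cut. Pattern $a$ cuts all the existing gaps among $i-1,i,i+1$, and pattern $b$ cuts all of them except gap $i$.

A Rudvalis step is the rotation $x\mapsto x-1\pmod n$, followed with probability $1/2$ by $s_{n-1}$. The product of $n$ steps is therefore $s_{n-1}^{\xi_{n-1}}\cdots s_1^{\xi_1}s_0^{\xi_0}$, with fair bits $\xi_j$. For $i\ge1$, $s_i$ commutes with all $s_j$, $j\ge i+2$. So we can take the patterns $(\xi_i,\xi_{i+1})=(0,0)$ and $(1,0)$, omitting the second bit when $i=n-1$.

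A local $3$-cycle is a product of two adjacent transpositions. Hence
\[
\sum_{c\text{ local}}\|\nabla_c\sqrt{\nu_s}\|^2\le C\big(H(s-L)-H(s)\big),
\]
with $L=1$ for the overhand shuffle and $L=n$ for the Rudvalis shuffle. In both cases $L/\theta$ is of order $n^{-2}$, and averaging over $s\in I_t$ gives \eqref{Aloc}. The two patterns give opposite signs, so the mean sign of $L$ steps is bounded away from $\pm1$. This proves (C).

\subsection{Diffusion bounds}

Fix $q\ne0$ and $|\psi|\le1$. We apply Lemma \ref{wilson} with $\delta=Cn^{-1/2}$ to $W(\sigma)=\frac1n\sum_x\psi(x)\varphi(\sigma(x))$, for a suitable $\varphi$.

\medskip

\emph{Overhand shuffle.} Let $k=\pi q/n$ and $\varphi(x)=\cos(k(x-\frac12))$ for $x\in\Z$. Suppose first that all the gaps of $\Z$ are cut independently. Then $x$ is sent to $x+G-G'$, where $G,G'$ are independent and $\bbP(G=j)=p(1-p)^j$ for $j\geq0$. So $\varphi$ is an eigenfunction, with eigenvalue
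\[
e^{-\lambda}=|\bbE e^{ikG}|^2=\frac{p^2}{p^2+2(1-p)(1-\cos k)},\qquad\theta\lambda\to q^2 .
\]
The true shuffle is obtained by adding cuts at the two ends of the deck. This affects only the packets that straddle an end. Since $\varphi'$ vanishes at $\frac12$ and at $n+\frac12$, the oscillation of $\varphi$ on such a packet is $O(\ell^2/n^2)$, where $\ell$ is its length. Packet lengths have bounded moments, so the drift error of $W$ is $O(n^{-3})$.

Changing one cut changes $W$ by $O(\ell^2/n^2)$, where $\ell$ is now the length of the merged packet. By the Efron--Stein inequality, the conditional variance of one step is $O(n^{-3})$.

\medskip

\emph{Rudvalis shuffle.} We use Wilson's eigenfunctions \cite{W03}. A card moves from $x$ to $x-1$ if $1<x<n$. From $1$ and from $n$ it moves to a uniform point of $\{n-1,n\}$. Therefore
\[
\varphi(x)=e^{\lambda(x-1)}\quad(x<n),\qquad\varphi(n)=1,
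\]
is an eigenfunction with eigenvalue $e^{-\lambda}$ whenever $e^{(n-2)\lambda}=2e^{-\lambda}-1$. Take the branch
\[
(n-2)\lambda-\log(2e^{-\lambda}-1)=2\pi iq,\qquad\text{that is,}\qquad n\lambda+\lambda^2+O(\lambda^3)=2\pi iq .
\]
By the contraction principle it has a solution
\[
\lambda=\frac{2\pi iq}n+\frac{4\pi^2q^2}{n^3}+O(n^{-4}),
\]
and then $\varphi(x)=e_q(x/n)+O(1/n)$. There is no drift error. The two outcomes of a step differ by $s_{n-1}$, and $\varphi(n-1)-\varphi(n)=O(1/n)$. So the conditional variance of one step is $O(n^{-4})$.

\medskip

In both cases, Lemma \ref{wilson} gives the hypothesis of Lemma \ref{fourier}, with $v=0$ and $v=T\theta/n$ respectively. Thus (B) holds, and Theorem \ref{crit} gives $\Tm(\gep)\le(\frac12+o(1))\theta\log n$. The case $q=1$ of Lemma \ref{wilson} gives the matching lower bound. \qed

\section{The torus shuffle}\label{storus}

The function $x\mapsto e_q(x/N)$ is an eigenfunction for one card, with decay rate
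\[
\lambda_q=\frac1{2N}\sum_{j=1}^2\big(1-\cos(2\pi q_j/N)\big).
\]
We set $\theta=1/\lambda_{(1,0)}\sim N^3/\pi^2$.

\subsection{Upper bound on $\Tm$}

One move changes $W=\frac1n\sum_x\psi(x)e_q(\sigma(x)/N)$ by $O(1/n)$. So the first part of Lemma \ref{wilson} applies with $\delta=CN^{-1/2}$, and Lemma \ref{fourier} gives (B). The sign is constant for odd $N$ and flips at rate one for even $N$, which gives (C).

The commutator of a row rotation and a column rotation is a local $3$-cycle. Using these commutators one at a time would lose a factor $N$ in (A), so we use many at once. For a row or column $L$, let $R_L$ be its unit rotation in the positive direction.

\begin{lemma}\label{lines}
For $Q\in\cP_m$ and $h\in\ell^2(\Gamma)$,
\[
\cD_Q(h)\le C\ell_m^2\,\cE_Q,\qquad\text{where}\quad\cE_Q:=\sum_{L\text{ meets }Q}\|\nabla_{R_L}h\|^2 .
\]
\end{lemma}

\begin{proof}
Split the rows meeting $Q$ into at most five classes, so that two rows of a class are at distance at least $3$ on the torus. Do the same for the columns. Fix a class $I_0$ of rows and a class $J_0$ of columns. Choose independent uniform signs $(s_i)_{i\in I_0}$, $(s'_j)_{j\in J_0}$ and uniform subsets $I\subset I_0$, $J\subset J_0$. Put
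\[
a=\prod_{i\in I}R_i^{s_i},\qquad b=\prod_{j\in J}R_j^{s'_j}.
\]
The row rotations commute. On a joint eigenvector with eigenvalues $e^{\mathrm i\xi_i}$, the operator $\bbE(a-1)^*(a-1)$ acts as
\[
2-2\prod_i\frac{1+\cos\xi_i}2\le\sum_i(1-\cos\xi_i).
\]
Hence $\bbE\|\nabla_ah\|^2\le\cE_Q$, and likewise for $b$.

Let $x$ be the crossing of row $i$ and column $j$. Following each card shows that $(ba)^{-1}ab=\prod_{i\in I,j\in J}c_{ij}$, where $c_{ij}$ is a $3$-cycle on the triple $\{x,\,x-(s_i,0),\,x-(0,s'_j)\}$ that does not depend on $I,J$. For fixed signs, these triples are disjoint. So the $c_{ij}$ generate a copy of $\Z_3^{I_0\times J_0}$. Let $\Pi$ be the average over this group.

A nontrivial character of this group, evaluated at the commutator, is given by a nonzero bilinear form modulo $3$ in the indicators of $I$ and $J$. It differs from $1$ with probability at least $1/4$, as one sees by conditioning on all but two indicators that carry a nonzero coefficient. Therefore
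\[
\bbE\|h-\Pi h\|^2\le C\,\bbE\|\nabla_{(ba)^{-1}ab}h\|^2\le C\cE_Q .
\]
Each of the four sign patterns $(\pm s,\pm s')$ is uniformly distributed. So we can fix $s,s'$ such that $\|h-\Pi h\|^2\le C\cE_Q$ for all four.

Doing this for all pairs of classes gives projections $\Pi_1,\dots,\Pi_r$, with $r\le100$ and $\|h-\Pi_kh\|^2\le C\cE_Q$. Every L-shaped triple with its corner in $Q$ occurs in one of them. Put $\phi_0=h$, $\phi_k=\Pi_k\phi_{k-1}$ and $\phi=\phi_r$. Since $\|h-\phi_k\|\le\|h-\Pi_kh\|+\|h-\phi_{k-1}\|$, we have
\begin{equation}\label{close}
\|h-\phi\|^2\le C\cE_Q,\qquad\|h\|^2-\|\phi\|^2=\sum_k\|\phi_k-\phi_{k-1}\|^2\le C\cE_Q .
\end{equation}

We now use the argument of the detectability lemma of Anshu, Arad and Vidick \cite{AAV}. Factor each $\Pi_k$ into the projections $(1+c+c^2)/3$ of its $3$-cycles. List all the factors as $P_1,P_2,\dots$ in the order in which they are applied, and set $h_0=h$, $h_j=P_jh_{j-1}$. The quantity $\|(1-P_i)h_j\|$ vanishes at $j=i$. It does not increase at a later step $j$ if $P_j$ commutes with $P_i$. Otherwise it increases by at most $\|h_j-h_{j-1}\|$. Each $P_i$ commutes with all but boundedly many $P_j$, so
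\[
\sum_i\|(1-P_i)\phi\|^2\le C\sum_j\|h_j-h_{j-1}\|^2=C(\|h\|^2-\|\phi\|^2)\le C\cE_Q .
\]
A straight local $3$-cycle is a word of bounded length in the L-shaped ones with corner at its midpoint. In particular $\Gamma\supset A_\Lambda$, and Lemma \ref{paths} gives $\cD_Q(\phi)\le C\ell_m^2\cE_Q$. Finally $\cD_Q(h)\le2\cD_Q(\phi)+8|Q|\|h-\phi\|^2$, and we conclude by \eqref{close}, as $|Q|\le C\ell_m^2$.
\end{proof}

Each line meets $O(N/\ell_m)$ boxes of $\cP_m$, and each rotation has rate $1/(4N)$. Lemma \ref{lines} and \eqref{prod} thus give
\[
\cD_m(\sqrt{\nu_s})\le-CN^2\ell_mH'(s)\le-C2^{-m/2}\theta H'(s).
\]
This proves (A), and Theorem \ref{crit} gives $\Tm(\gep)\le(1+o(1))\theta\log N$.

\subsection{Lower bound on $\Tm$}

The value $\delta=CN^{-1/2}$ is too large to give a sharp lower bound. We improve the variance estimate by means of \eqref{decay}.

Take $q=(1,0)$. Order the sites by their first coordinate, and let $\psi=1$ on the first $\lfloor n/2\rfloor$ sites and $\psi=-1$ on the others. Then $|W_0|\to2/\pi$. Column moves do not change $W$. A rotation of the row $L$ changes it by $(e^{\pm2\pi i/N}-1)U_L/n$, where
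\[
U_L=\sum_{y\in L}\psi(\sigma^{-1}(y))\,e_q(y/N).
\]
If the signs $\psi(\sigma^{-1}(y))$ were independent and fair, the $U_L$ would be independent and sub-Gaussian. The mean of $\exp(\sum_L|U_L|^2/(CN))$ would then be at most $2^N$, for $C$ large. Under $\mu$, the signs are independent fair signs conditioned on their sum, an event of probability at least $1/(n+1)$. The entropy inequality therefore gives
\[
\nu_s\Big(\sum_L|U_L|^2\Big)\le CN\big(N+H(s)\big).
\]
The process $e^{t/\theta}W_t$ is a martingale. Using \eqref{decay} with $\gep=1/2$, we find
\[
\var(e^{t/\theta}W_t)\le\frac C{\theta n^2}\int_0^te^{2s/\theta}\big(n+NH(s)\big)\,ds\le\frac{Ce^{2t/\theta}}n+\frac{Ce^{t/(2\theta)}\log n}N .
\]
At time $t=(\frac12-\eta)\theta\log n$ the right-hand side tends to zero. So $|W_t|\ge\frac12n^{-1/2+\eta}$ with probability $1-o(1)$. Letting $t\to\infty$ in the same estimate gives $\mu(|W|^2)\le C/n$. Hence $\|\nu_t-\mu\|_{\rm TV}\to1$ for every $\eta\in(0,\frac12)$. \qed

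\section{The fifteen puzzle}\label{spuzzle}

Let $z\in Z=\Z_N^2$ be the position of the hole. We record the positions of the tiles relative to the hole, so that $\Lambda=\Z_N^2\setminus\{0\}$. A move of the hole by a unit vector $e$ is then left multiplication by $(g_e,e)$, where
\[
g_e(y)=y-e\quad(y\ne e),\qquad g_e(e)=-e .
\]
So the puzzle is a random walk on $S_\Lambda\times Z$, with four generators of rate $1/4$. We set $\theta=(\pi-1)N^4/\pi^2$.

\subsection{Entropy production}

Call a $3$-cycle \emph{accessible} if its support is connected in the torus and contains a neighbor of the origin. On an ordinary $9\times9$ board, every even permutation of the tiles is produced by a closed path of the hole \cite{JS}. Hence an accessible $3$-cycle $c$ is a word of bounded length in the generators, and \eqref{prod} gives
\begin{equation}\label{acc}
\|\nabla_c\sqrt{\nu_s}\|^2\le-CH'(s).
\end{equation}

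A general local $3$-cycle $c$ is a long word, and comparing it directly with the generators is too costly. We go back instead to the last time at which the hole was next to it. Fix $s>\theta$, and let $B_u$ be the product of the increments made during $[s-u,s]$. As $u$ increases, the support of $B_u^{-1}cB_u$ is translated by a simple random walk, until the first time $\tau$ at which this $3$-cycle is accessible. In particular $c$ is conjugate to an accessible cycle by a word in the generators, so $\Gamma\supset A_\Lambda$. Mean hitting times on the torus are $O(N^2\log N)$. By the Markov property, $\bbP(\tau>\theta)\le e^{-N}$ for large $N$.

The time $\tau'=\tau\wedge\theta$ is a stopping time for the reversed Poisson process of increments. Therefore $\nu_s=\bbE[B_{\tau'}\nu_{s-\tau'}]$. By convexity and \eqref{acc},
\[
\|\nabla_c\sqrt{\nu_s}\|^2\le\bbE\big\|\nabla_{B_{\tau'}^{-1}cB_{\tau'}}\sqrt{\nu_{s-\tau'}}\big\|^2\le-C\,\bbE[H'(s-\tau')]+2e^{-N}.
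\]
The law of $\tau'$ does not depend on $s$. Averaging over $s\in I_t$ bounds the right-hand side by
\[
\frac C\theta\big(H(t)-H(t+2\theta)\big)+2e^{-N}.
\]
Summing over the $O(N^2)$ local $3$-cycles gives \eqref{Aloc}.

The image of $X_t$ in $\Gamma/A_\Lambda$ is the pair $({\rm sign}\,\sigma_t,z_t)$. This is a homomorphic image of the simple random walk on $\Z_{2N}^2$, whose relative entropy at time $\theta$ tends to zero. So (C) holds.

\subsection{Diffusion bounds}

It remains to construct approximate eigenfunctions for one tile. Let $\mathsf e_1,\mathsf e_2$ be the coordinate vectors, and let $\Delta u(y)=\frac14\sum_e(u(y+e)-u(y))$. Let $a$ be the potential kernel of the torus, defined by
\[
\Delta a=\ind_{\{0\}}-N^{-2},\qquad a(0)=0 .
\]
It has the symmetries of the lattice, and $a(\mathsf e_1)=1-N^{-2}$. We use the following standard consequences of the local limit theorem; see \cite{LaLi}. One has $a=O(\log N)$. The first and second differences of $a$ at $y$ are $O((1+|y|)^{-1})$ and $O((1+|y|)^{-2})$. Finally, $a$ converges pointwise to the potential kernel of $\Z^2$, so that
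\[
A:=a(2\mathsf e_1)\to4-\frac8\pi,\qquad a(\mathsf e_1+\mathsf e_2)\to\frac4\pi,\qquad f:=\frac{4-A}{4+A}\to\frac1{\pi-1}.
\]

Define
\begin{align*}
\chi_j(y)&=a(y+\mathsf e_j)-a(y-\mathsf e_j),\\
\zeta(y)&=a(y+\mathsf e_1)+a(y-\mathsf e_1)-a(y+\mathsf e_2)-a(y-\mathsf e_2).
\end{align*}
Note that $4+\zeta(\mathsf e_1)\to8-16/\pi>0$. Fix $q\ne0$, put $k=2\pi q/N$, and set
\[
u=1-\frac{i(k_1\chi_1+k_2\chi_2)}{4+A}+\beta a+\gamma\zeta,\qquad\beta=\frac{f|k|^2}4,\qquad\gamma=\frac{f(k_1^2-k_2^2)}{4(4+\zeta(\mathsf e_1))}.
\]
Then $u(0)=1$ and $u=1+O(1/N)$.

A tile in relative position $y$ has true position $z+y$. This changes only when the hole moves by $e=y$, and it then changes by $-e$. So the generator maps $e^{ik\cdot(z+y)}u(y)$ to $e^{ik\cdot(z+y)}Lu(y)$, where
\[
Lu(y)=\Delta u(y)+\tfrac14\ind_{\{|y|=1\}}\big(e^{-ik\cdot y}u(-y)-1\big).
\]
Put $\lambda=\beta/N^2$, so that $\theta\lambda\to|q|^2$. For $|y|>1$ we have $Lu(y)=-\lambda$. For $|y|=1$, write $\omega=k\cdot y$, and take the upper sign if $y$ is horizontal and the lower sign otherwise. Then
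\begin{align*}
\Delta u(y)&=\frac{i\omega}{4+A}-\lambda\pm\gamma,\\
e^{-i\omega}u(-y)-1&=-\frac{4i\omega}{4+A}-\frac{f\omega^2}2+\beta\pm\gamma\zeta(\mathsf e_1)+O(N^{-3}).
\end{align*}
Since $\beta-f\omega^2/2=\mp f(k_1^2-k_2^2)/4$, the choice of $\gamma$ gives $Lu(y)=-\lambda+O(N^{-3})$. Altogether,
\begin{equation}\label{err}
\sum_{y\in\Lambda}|Lu(y)+\lambda u(y)|=O(N^{-3}),\qquad\sum_y|u(y-e)-u(y)|=O\Big(\frac{\log N}N\Big),
\end{equation}
where the second estimate follows from the bounds on the differences of $a$.

For $|\psi|\le1$, let
\[
W(\sigma,z)=\frac1n\sum_{x\in\Lambda}\psi(x)\,e^{ik\cdot(z+\sigma(x))}u(\sigma(x)).
\]
By \eqref{err}, $|\cL W+\lambda W|=O(N^{-5})$. Also, one move changes $W$ by $O(N^{-3}\log N)$, the displaced tile contributing $O(N^{-3})$. Thus Lemma \ref{wilson} applies with $\delta=CN^{-1}\log N=n^{-1/2+o(1)}$.

It gives the hypothesis of Lemma \ref{fourier} with $v=z_{T\theta}/N$. So (B) holds, and Theorem \ref{crit} yields $\Tm(\gep)\le(1+o(1))\theta\log N$. The case $|q|=1$ of Lemma \ref{wilson} gives the matching lower bound. This completes the proof of Theorem \ref{main}. \qed

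\end{document}
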